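\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sha}{Sha}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A'}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\dbF}{\mathbb{F}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\ot}{\otimes}
\newcommand{\sym}[1]{\langle #1\rangle}

\begin{document}

\title[The Zassenhaus filtration over global fields]
{The Zassenhaus filtration, cup products, and representations of Galois groups of global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

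\begin{abstract}
Let $G$ be the absolute Galois group of a global field of characteristic $\neq p$, and let $q$ be a power of $p$.
For $n\leq q+2$ we show that the $n$th term of the $p$-Zassenhaus filtration of $G$ is the intersection of the kernels of the unipotent $n$-dimensional representations of $G$ over $\dbF_q$.
For $n\geq24q+30$ this is false.
Thus global fields satisfy the Kernel Unipotent Conjecture of Min\'a\v c and T\^an when $n\leq p+2$, and they satisfy it for all $n$ once $\dbF_p$ is replaced by its algebraic closure.
The proof rests on a local--global principle for unipotent representations, valid in every dimension.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $p$ is a prime number and $k$ is a finite field of characteristic $p$ with $q$ elements.
For a profinite group $G$ we denote its \textbf{$p$-Zassenhaus filtration} by $G_{(n)}$, so that
\[
G_{(1)}=G,\qquad G_{(n)}=G_{(\lceil n/p\rceil)}^p\prod_{i+j=n}[G_{(i)},G_{(j)}].
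\]
Let $\U_n(k)$ be the group of upper unitriangular $n\times n$ matrices over $k$.
Each continuous homomorphism $G\to\U_n(k)$ is trivial on $G_{(n)}$.
We say that $G$ has the \textbf{kernel $n$-unipotent property over $k$} if the kernels of these homomorphisms intersect exactly in $G_{(n)}$.

Efrat proved that free pro-$p$ groups have this property over $\dbF_p$ for all $n$ \cite[Th.~A]{Efrat14}.
He deduced this from a theorem on groups whose relations lie in the $(n-1)$st term of the filtration and which satisfy a condition on Massey products \cite[Th.~A']{Efrat14}.
For $n\geq4$ the assumption on the relations forces all cup products of classes of degree $1$ to vanish, so it excludes the Galois groups of number fields.
It is also present in the recent variant by Min\'a\v c, T\^an and Tr\`a \cite{MTT25}, where $\U_n(\dbF_p)$ is replaced by a larger family of groups.

The \textsl{Kernel Unipotent Conjecture} of Min\'a\v c and T\^an (\cite{MT17}, \cite{MT15}) predicts the property over $\dbF_p$, for all $n$, for the absolute Galois group $G_F$ of any field $F$ containing a root of unity of order $p$.
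The case $n=3$ is known (\cite{MS96}, \cite{EM11}, \cite{EM17}).
Min\'a\v c and T\^an settled odd rigid fields and Demushkin groups of rank $2$ \cite{MT15}, as well as all Demushkin groups for $n=4$ (see \cite[\S1]{MTT25}).
I know of no published case with $n\geq4$ where $F$ is a number field.

Our main result extends Efrat's theorem to global fields, with no assumption on relations, Massey products or roots of unity.

\begin{thmA}
Let $F$ be a global field of characteristic $\neq p$ and let $n\leq q+2$.
Then $G_F$ has the kernel $n$-unipotent property over $k$.
\end{thmA}

In particular, global fields satisfy the conjecture for a given $n$ at all primes $p\geq n-2$, and for $n=4$ at all primes.
If $k$ is allowed to grow, the restriction on $n$ disappears:

\begin{thmAA}
Let $\bar G$ be the maximal pro-$p$ Galois group of a global field, and let $n\geq1$.
An element of $\bar G$ lies in $\bar G_{(n)}$ if and only if it is killed by every continuous representation $\bar G\to\GL_n(\bar\dbF_p)$.
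\end{thmAA}

Both theorems come from a local--global principle which holds for all $n$ and $k$.
The \textbf{symbol} of a representation $\rho\colon G\to\U_{n+1}(k)$ is
\[
\sym\rho=\rho_{12}\ot\rho_{23}\ot\cdots\ot\rho_{n,n+1}\in H^1(G,k)^{\ot n}.
\]
Let $C_n(G)$ be the $k$-span of all such symbols.
For a place $v$ of $F$ let $G_v\leq G_F$ be a decomposition group.
Put $H=H^1(G_F,k)$.

\begin{thmB}
Let $F$ be a global field of characteristic $\neq p$.
A tensor $t\in H^{\ot n}$ lies in $C_n(G_F)$ if and only if, for every place $v$ and all $i,j\geq0$ with $i+j\leq n$, restriction of the factors $i+1,\ldots,i+j$ to $G_v$ takes $t$ into
\[
H^{\ot i}\ot C_j(G_v)\ot H^{\ot(n-i-j)}.
\]
\end{thmB}

The coefficient field in Theorem A really has to grow linearly with $n$.
For the corresponding statement about the augmentation ideal $I$ of $k[[G_F]]$ we find the exact range.

\begin{thmC}
Let $F$ be a global field of characteristic $\neq p$.
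\begin{enumerate}
\item[(a)]
The annihilators of the representations $G_F\to\U_n(k)$ intersect in $I^n$ if and only if $n\leq q+1$.
\item[(b)]
If $n\geq24q+30$, then $G_F$ does not have the kernel $n$-unipotent property over $k$.
\end{enumerate}
\end{thmC}

Hence Theorem A' is false with $\dbF_p$ in place of $\bar\dbF_p$, and the bound in Theorem A is optimal up to an absolute constant factor.
We do not decide the property for $q+3\leq n\leq24q+29$.

When $n=2$, $k=\dbF_p$ and $\mu_p\subset F$, Theorem B amounts to Tate's theorem on the injectivity of the Galois symbol for global fields \cite{Tate76}.
The heart of our proof is a version of that theorem with coefficients in a unipotent module (Theorem \ref{relations}).
As in Tate's work, we obtain it by a common slot argument.
The link between unipotent representations and cohomological products goes back to Dwyer \cite{Dwyer75}.
Two neighboring results, which we do not use, are Positselski's Koszulity theorem \cite{Pos14} and the Massey vanishing theorem of Harpaz and Wittenberg \cite{HW23}.

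\section{Preliminaries on unipotent representations}
Let $G$ be a profinite group and $H=H^1(G,k)$.
Modules are discrete $k[G]$-modules, tensor products are over $k$, and homomorphisms and cocycles are continuous.
A finite module is \textbf{unipotent} if its composition factors are trivial.

A $1$-cocycle $z$ with values in a module $V$ defines an extension
\[
0\to V\to E_z\to k\to0,
\]
whose connecting maps are, up to sign, cup products with $z$.
For $\rho\colon G\to\U_n(k)$ let $M_\rho=k^n$ be the module of column vectors.
The homomorphisms $G\to\U_{n+1}(k)$ with upper left corner $\rho$ are
\[
\rho[e]=\begin{pmatrix}\rho&e\\0&1\end{pmatrix},\qquad e\in Z^1(G,M_\rho).
\]
Let $\bar e\in H$ be the last coordinate of $e$.
Then $M_{\rho[e]}=E_e$ and $\sym{\rho[e]}=\sym\rho\ot\bar e$.
For $b\in H$ the long exact sequence gives
\begin{equation}
\label{lifting}
e\cup b=0\text{ in }H^2(G,M_\rho)\iff b=\bar y\text{ for some }y\in Z^1(G,M_{\rho[e]}).
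\end{equation}

Let $I^n$ be the closed $n$th power of the augmentation ideal of $k[[G]]$.
By the theorem of Jennings, $G_{(n)}=G\cap(1+I^n)$ (see \cite[\S6]{Efrat14}).
Let $K_n=K_n(G)$ be the space of continuous linear forms on $I^n/I^{n+1}$.
We view $f\in K_n$ as the element
\[
(g_1,\ldots,g_n)\mapsto f\bigl((g_1-1)\cdots(g_n-1)\bigr)
\]
of $H^{\ot n}$.
Let $R_n=R_n(G)\subseteq H^{\ot n}$ be the common kernel of the $n-1$ maps which take the cup product of two adjacent factors.
The spaces $K_n$ and $R_n$ commute with extensions of $k$.
For $n\leq1$ we have $C_n=K_n=R_n=H^{\ot n}$.
Finally, for $b\in H$ and $t\in H^{\ot(n-1)}$ let $b*t$ be the sum of the $n$ tensors obtained by inserting $b$ into $t$.

\begin{lem}
\label{inclusions}
\begin{enumerate}
\item[(a)] $C_n\subseteq K_n\subseteq R_n$.
\item[(b)] Let $n\geq2$, $b\in H$ and $t\in C_{n-1}$.
Then $b*t\in K_n$, and $(b*t)(\sigma-1)=0$ for all $\sigma\in G_{(n)}$.
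\end{enumerate}
\end{lem}
\begin{proof}
(a) For $\rho\colon G\to\U_{n+1}(k)$, the linear extension of $\rho_{1,n+1}$ kills $I^{n+1}$ and induces $\sym\rho$ on $I^n/I^{n+1}$.
Next, extend a given $f\in K_n$ to a continuous linear form on $k[[G]]$.
For $\alpha\in I^{i-1}$ and $\beta\in I^{n-i-1}$, the $2$-cocycle $f(\alpha(g-1)(h-1)\beta)$ is the coboundary of $g\mapsto-f(\alpha(g-1)\beta)$.
Hence $f\in R_n$.

(b) We may assume that $t=\sym\rho$.
The function $b\rho_{1n}$ is a matrix coefficient of $E_b\ot M_\rho$.
The identity
\[
g\ot g-1=(g-1)\ot1+1\ot(g-1)+(g-1)\ot(g-1)
\]
shows that it kills $I^{n+1}$ and induces $b*t$.
It vanishes at $\sigma$ and at $1$, because $b$ does.
\end{proof}

Let $J_n\supseteq I^n$ be the intersection of the annihilators of the modules $M_\rho$, for $\rho\colon G\to\U_n(k)$.

\begin{lem}
\label{criterion}
\begin{enumerate}
\item[(a)] If $C_m=K_m$ for all $m<n$, then $J_n=I^n$.
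If $C_{n-1}\neq K_{n-1}$, then $J_n\neq I^n$.
\item[(b)] If $K_m$ is spanned by $C_m$ and $H*C_{m-1}$ for $2\leq m<n$, then $G$ has the kernel $n$-unipotent property over $k$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x\in I^m$ and $\rho\colon G\to\U_{m+1}(k)$, the upper right entry of $\rho(x)$ is $\sym\rho(x)$ and all other entries are zero.
For $m<n$ we can add a trivial summand to $\rho$ to make it $n$-dimensional.
Now (a) follows, since $K_m$ separates the points of $I^m/I^{m+1}$ and no proper subspace does.
For (b) take $x=\sigma-1$ with $\sigma\in G_{(m)}\setminus G_{(m+1)}$, and use Lemma \ref{inclusions}(b).
\end{proof}

\section{Local symbols}
From now on $F$ is a global field of characteristic $\neq p$ and $G=G_F$.
We write $H_v=H^1(G_v,k)$, and $x_v$ for the restriction of a class $x$ to $G_v$.
Call $v$ \textbf{tame} if it is finite, $v\nmid p$ and $\mu_p\subset F_v$.

By local duality \cite[Ch.~VII]{NSW}, either $H^2(G_v,k)=0$, or $H^2(G_v,k)\cong k$ and the cup product is a non-degenerate skew-symmetric form on $H_v$.
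In the second case $\dim H_v$ is $1$ if $v$ is real, is at least $3$ if $v\mid p$, and is $2$ otherwise, that is, if $v$ is tame.
At a tame place the unramified classes form a line which is its own orthogonal complement.

A \textbf{chain} is a tensor $\chi_1\ot\cdots\ot\chi_n$ with $0\neq\chi_i\in H_v$ and $\chi_i\cup\chi_{i+1}=0$ for all $i$.
Every nonzero symbol of $G_v$ is a chain.
For $k=\dbF_p$, part (a) below is contained in the strong Massey vanishing property of Demushkin groups, due to Min\'a\v c--T\^an and P\'al--Szab\'o (see \cite[Th.~3.5]{PS18}).

\begin{prop}
\label{local}
\begin{enumerate}
\item[(a)] If $\chi_1\ot\cdots\ot\chi_n$ is a chain, then $\chi_1,\ldots,\chi_n$ is the superdiagonal of a homomorphism $G_v\to\U_{n+1}(k)$.
\item[(b)] If $v$ is not tame, then $C_n(G_v)=R_n(G_v)$ for all $n$.
\item[(c)] If $v$ is tame, then $\dim R_n(G_v)=n+1$ and $\dim C_n(G_v)=\min(n,q)+1$.
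\item[(d)] Let $v$ be tame and let $a,b$ be a basis of $H_v$ with $a$ unramified.
Then $R_{q+1}(G_v)$ is spanned by $C_{q+1}(G_v)$ and $b*a^{\ot q}$.
\end{enumerate}
\end{prop}
\begin{proof}
If $H^2(G_v,k)=0$, then $H^2$ vanishes on all unipotent modules, and (\ref{lifting}) gives (a) and (b).
So let $H^2(G_v,k)\cong k$.
Put $d=\dim H_v$ and $R_n=R_n(G_v)$.

(a) Start with the trivial one-dimensional $\rho$ and $e=\chi_1$.
Suppose that $\rho[e]$ has superdiagonal $\chi_1,\ldots,\chi_j$, and that the last coordinate map $H^2(G_v,M_\rho)\to H^2(G_v,k)$ is injective.
Then $e\cup\chi_{j+1}=0$, so (\ref{lifting}) provides the next column.
Moreover, $\chi_j\cup H_v\neq0$, so $e\cup H_v=H^2(G_v,M_\rho)$.
Hence $H^2(G_v,M_{\rho[e]})\to H^2(G_v,k)$ is again injective, and we may continue.

(b) If $d=1$, then $R_n=0$ for $n\geq2$.
Let $d\geq2$.
The cup product of the last two factors is a map $\partial\colon R_m\ot H_v\to R_{m-1}$ with kernel $R_{m+1}$.
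Put $\partial_au=\partial(u\ot a)$.
We claim that for linearly independent $a_1,\ldots,a_r$ with $r<d$,
\begin{equation}
\label{onto}
(\partial_{a_1},\ldots,\partial_{a_r})\colon R_m\to R_{m-1}^r\quad\text{is surjective.}
\end{equation}
By non-degeneracy, the same formula defines a surjection on $R_{m-1}\ot H_v$.
This settles $m=1$.
For $m\geq2$ take $c\neq0$ orthogonal to all $a_i$.
By induction $\partial_c\colon R_{m-1}\to R_{m-2}$ is onto, so $R_{m-1}\ot H_v=R_m+R_{m-1}\ot c$.
The second summand is killed by our map, and (\ref{onto}) follows.

Now let $d\geq3$.
We show by induction on $n$ that, for every subspace $U\subseteq H_v$, the space $R_n\cap(H_v^{\ot(n-1)}\ot U)$ is spanned by chains ending in $U$.
This is clear for $n=1$.
For $n\geq2$ write an element of this space as $t=\sum_{i=1}^ru_i\ot a_i$, with $u_i\in R_{n-1}$ and independent $a_i\in U$.
If $r\geq2$, then (\ref{onto}) gives $u\in R_{n-1}$ with $\partial_{a_1}u=\partial_{a_r}u=\partial_{a_r}u_r$.
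In
\[
u_r\ot a_r=(u_r-u)\ot a_r+u\ot(a_r-a_1)+u\ot a_1
\]
the first two terms lie in $R_n$.
By induction on $r$, therefore, $t$ is a sum of tensors $u\ot a\in R_n$ with $0\neq a\in U$.
Apply the induction hypothesis to $u$ and the subspace $a^\perp$.
Together with (a), this gives (b).

(c) By (\ref{onto}), $\dim R_n=2\dim R_{n-1}-\dim R_{n-2}$, so $\dim R_n=n+1$.
For $n\geq1$ there are $q+1$ chains up to scalars, one for each line in $H_v$, and two different ones have non-proportional entries in every position.
Given at most $n+1$ of them, a tensor product of linear forms can thus kill all but any prescribed one.
So they are linearly independent.

(d) Write $b\cup b=\epsilon\,a\cup b$.
Up to scalars, the chains of length $q+1$ are $a^{\ot(q+1)}$ and $t_c=\bigotimes_{i=0}^q(b+(c+i\epsilon)a)$, for $c\in k$.
Suppose that $b*a^{\ot q}=\lambda a^{\ot(q+1)}+\sum_c\lambda_ct_c$.
The coefficient of $a^{\ot j}\ot b^{\ot(q+1-j)}$ gives
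\[
\sum_c\lambda_c\prod_{i=0}^{j-1}(c+i\epsilon)=0,\qquad 0\leq j\leq q-1.
\]
By Vandermonde's determinant all $\lambda_c$ vanish, which is absurd.
So $b*a^{\ot q}\notin C_{q+1}(G_v)$.
Now use (c) and Lemma \ref{inclusions}.
\end{proof}

\section{Cohomological duality}
The letters $S,T$ will denote finite sets of places.
For a finite module $M$ we put $H^i(M)=H^i(G,M)$ and $M^\vee=\Hom_k(M,k\ot_{\dbF_p}\mu_p)$.
Let $H^i_S(M)$ (resp., $\Sha^i(M)$) consist of the classes in $H^i(M)$ which vanish at all places of $S$ (resp., at all places).
A finite Galois extension $L/F$ \textbf{splits} $M$ if $G_L$ acts trivially on $M$ and on $\mu_p$.
We call $S$ \textbf{large for $L$} if it contains the infinite places, the places over $p$, and the places ramified in $L$.

The trace of $k/\dbF_p$ identifies $M^\vee$ with the Cartier dual of $M$.
So local duality gives perfect $k$-valued pairings $\inv_v(x\cup y)$ between $H^i(G_v,M)$ and $H^{2-i}(G_v,M^\vee)$, with the modified $H^0$ at infinite places.
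We use the following parts of the Poitou--Tate theorem \cite[Ch.~I, Th.~4.10]{Milne}.
\begin{enumerate}
\item[(D1)] $\Sha^2(M)$ and $\Sha^1(M^\vee)$ are dual, functorially in $M$.
\item[(D2)] The images of $H^1(M)$ and $H^1(M^\vee)$ in the restricted products of the local groups are exact annihilators of each other.
Consequently, a family $(y_v)_{v\in S}$ comes from $H^1(M)$ if it is orthogonal to every class in $H^1(M^\vee)$ which vanishes outside $S$.
\item[(D3)] $H^2(M)\to\bigoplus_vH^2(G_v,M)\to H^0(M^\vee)^*$ is exact.
\end{enumerate}

We say that $M$ has \textbf{approximation at $S$} if the map $H^1(M)\to\prod_{v\in S}H^1(G_v,M)$ is surjective.

\begin{lem}
\label{WA}
\begin{enumerate}
\item[(a)] Let $L$ split $M$.
A family $y_v\in H^1(G_v,M)$, $v\in S$, comes from $H^1(M)$ provided that $y_v=0$ whenever $v$ ramifies in $L$.
\item[(b)] The module $k$ has approximation at every $S$, and $\Sha^2(k)=0$.
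\end{enumerate}
\end{lem}
\begin{proof}
By Chebotarev's theorem, a class in $H^1(M^\vee)$ which vanishes outside $S$ comes from $H^1(L/F,M^\vee)$ and vanishes on all cyclic subgroups of $\Gal(L/F)$.
So it vanishes at every place unramified in $L$.
For $M=k$ it is zero, as $p\nmid[F(\mu_p):F]$.
Apply (D1) and (D2).
\end{proof}

We will use (b), also for the coefficient field $\dbF_p$, without further mention.

Let $L$ split the finite module $V$.
A class $z\in H^1(V)$ restricts to a homomorphism $G_L\to V$.
We call $z$ \textbf{$(L,S)$-generic} if one of the following conditions holds:
\begin{enumerate}
\item[(G1)] $V=k^r$ with trivial action, and $z(G)=z(G_L)=\dbF_p^r$.
\item[(G2)] $V$ has a basis $\epsilon_1,\ldots,\epsilon_r$ such that, for every $i$ and every $\beta\in k$, some place $u\notin S$ splits completely in $L$ and satisfies $z(G_u)=\dbF_p\epsilon_i+\dbF_p\beta\epsilon_i$.
\end{enumerate}

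\begin{lem}
\label{generic}
Let $z\in H^1(V)$ be $(L,S)$-generic, and let $L$ split $M$.
\begin{enumerate}
\item[(a)] Let $h\colon G_L\to M^\vee$ be a homomorphism.
Suppose that on each decomposition group of $G_L$ outside $S$ it has the form $\ell\circ z$, with $\ell\in\Hom_k(V,M^\vee)$.
Then $h=\ell\circ z$ on $G_L$ for a unique such $\ell$.
\item[(b)] If $x\in H^1(L/F,M^\vee)$ vanishes at all $v\notin S$ with $z_v=0$, then $x$ vanishes at all places unramified in $L$.
\item[(c)] Every class in $H^1((M\ot E_z)^\vee)$ which vanishes outside $S$ comes from $H^1(L/F,M^\vee)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By Chebotarev's theorem $h$ vanishes on $\Ker(z|_{G_L})$.
So $h=\ell\circ z$ for an additive map $\ell$ on $z(G_L)$.
In case (G1), $\ell$ has a unique $k$-linear extension to $V$.
In case (G2), $z(G_L)=V$, and the places $u$ give $\ell(\beta\epsilon_i)=\beta\ell(\epsilon_i)$.

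(b) Represent $z$ by a cocycle.
Since $z(G)=z(G_L)$, every $\gamma\in\Gal(L/F)$ has a lift $g\in G$ with $z(g)=0$.
Apply Chebotarev's theorem to the image of $G$ in $V\rtimes\Gal(L/F)$.
It gives $v\notin S$ with $z_v=0$ whose decomposition group in $L/F$ is conjugate to $\langle\gamma\rangle$.
Hence $x$ vanishes on all cyclic subgroups.

(c) Put $E=(M\ot E_z)^\vee$ and let $x$ be the given class.
In the $G_L$-cohomology of
\[
0\to M^\vee\to E\to\Hom_k(V,M^\vee)\to0
\]
the first connecting map is $\ell\mapsto\pm\ell\circ z$.
It is injective, so $E^{G_L}=M^\vee$.
The image of $x$ in $H^1(G_L,\Hom_k(V,M^\vee))$ is a homomorphism which vanishes at almost all places, hence is zero.
Thus $x|_{G_L}$ comes from a homomorphism $h\colon G_L\to M^\vee$.
As $x$ vanishes outside $S$, part (a) applies to $h$, and $x|_{G_L}=0$.
Now use the inflation--restriction sequence.
\end{proof}

\begin{cor}
\label{generic WA}
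If $z$ is $(L,S)$-generic, then $E_z$ has approximation at $S$.
\end{cor}
\begin{proof}
Let $x\in H^1(E_z^\vee)$ vanish outside $S$.
By Lemma \ref{generic}(c) it comes from some $x'\in H^1(L/F,k^\vee)$.
If $v\notin S$ and $z_v=0$, then $k^\vee$ is a direct summand of $E_z^\vee$ over $G_v$, so $x'_v=0$.
By Lemma \ref{generic}(b), $x'$ vanishes at almost all places.
As in the proof of Lemma \ref{WA}, $x'=0$.
Apply (D2).
\end{proof}

The next result is a version with coefficients of the classical theorem on elements with prescribed Hilbert symbols.

\begin{prop}
\label{prescribed}
Let $L$ split $M$, let $S$ be large for $L$, and let $b=(b_1,\ldots,b_r)\in H^1(k^r)$ be $(L,S)$-generic.
Let $\eta_1,\ldots,\eta_r\in H^2_S(M)$.
Suppose that for every $v$ there is $y_v\in H^1(G_v,M)$ with $y_v\cup b_{i,v}=\eta_{i,v}$ for all $i$.
Then there is $y\in H^1(M)$ with $y\cup b_i=\eta_i$ for all $i$.
\end{prop}
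\begin{proof}
Let $\theta$ be a linear form on $H^2(M^r)$ which kills $H^1(M)\cup b$.
We must show that it kills $\eta=(\eta_i)$.

By Lemma \ref{generic}(c) and (D1), the map $\Sha^2(M^r)\to\Sha^2(M\ot E_b)$ is zero.
Hence $\Sha^2(M^r)\subseteq H^1(M)\cup b$, and $\theta$ factors through the localization map.
So there are $\theta_{i,v}\in H^0(G_v,M^\vee)$ with
\[
\theta(\xi)=\sum_v\sum_i\inv_v(\xi_{i,v}\cup\theta_{i,v}),\qquad\xi\in H^2(M^r).
\]
The classes $x_v=\sum_ib_{i,v}\cup\theta_{i,v}$ are unramified for almost all $v$, and their family is orthogonal to $H^1(M)$.
By (D2) they come from some $x\in H^1(M^\vee)$.

By Lemma \ref{generic}(a), $x|_{G_L}=\sum_ib_im_i$ with unique $m_i\in M^\vee$.
Since $x|_{G_L}$ and the $b_i|_{G_L}$ are $G$-invariant, so are the $m_i$.
By (D3), we may replace all $\theta_{i,v}$ by $\theta_{i,v}-m_i$ without changing $\theta$.
We may therefore assume that $x\in H^1(L/F,M^\vee)$.
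As $x_v=0$ whenever $b_v=0$, Lemma \ref{generic}(b) shows that $x_v=0$ for all $v\notin S$.
Since $\eta$ vanishes on $S$, we get
$\theta(\eta)=\sum_{v\notin S}\inv_v(y_v\cup x_v)=0$.
\end{proof}

\section{Relations between cup products}
Consider the cup product map $\cup\colon H^1(M)\ot H\to H^2(M)$.
A \textbf{null tensor} is a tensor $e\ot b$ with $e\cup b=0$.
For $t\in H^1(M)\ot H$ let $t|_v$ be its image in $H^1(M)\ot H_v$; only the second factor is restricted.
We say that $t$ is \textbf{split at $v$} if $t|_v$ is a sum of tensors $e\ot c$ with $e_v\cup c=0$.
This holds at almost all $v$, and it implies that $(\cup t)_v=0$.

\begin{thm}
\label{relations}
Let $M$ be a unipotent module split by $L$, and let $S$ be large for $L$.
\begin{enumerate}
\item[(a)] The map $\cup\colon H^1(M)\ot H^1_S(k)\to H^2_S(M)$ is surjective.
Its kernel is spanned by the null tensors $e\ot b$ with $b\in H^1_S(k)$.
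\item[(b)] Let $T\subseteq S$ and $t\in H^1(M)\ot H^1_T(k)$.
Suppose that $\cup t=0$ and that $t$ is split at every $v\in S$.
Then $t$ is a sum of null tensors $e\ot b$ with $b\in H^1_T(k)$.
\end{enumerate}
\end{thm}
\begin{proof}
We start with a local remark.
Let $v\notin S$ be tame and let $\chi\in H_v$ be ramified.
The cup product of two unramified classes at $v$ is zero, and
\begin{equation}
\label{nr}
H^1_{\rm nr}(G_v,M)\cup\chi=H^2(G_v,M).
\end{equation}
Indeed, this holds for $M=k$.
It follows in general by induction on $\dim M$, since $H^1_{\rm nr}$ is right exact on unramified modules.

\medskip

(a) Let $Q$ be the quotient of $H^1(M)\ot H^1_S(k)$ by the span of its null tensors.
Fix $w\notin S$ which splits completely in $L$; it is tame.
Let $X$ be the set of all $\dbF_p$-valued $\chi\in H^1_S(k)$ with $\chi_w\neq0$.
This set spans $H^1_S(k)$, and its elements satisfy (G1).
For $\chi\in X$ put $Z(\chi)=H^1(M)\cup\chi$.
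By Proposition \ref{prescribed},
\begin{equation}
\label{Z}
Z(\chi)=\{\eta\in H^2_S(M)\mid\eta_v\in H^1(G_v,M)\cup\chi_v\text{ for all }v\}.
\end{equation}
The condition at $w$ is automatic, as $G_w$ acts trivially on $M$.
The support of a class in $H^2_S(M)$ is finite, and consists of tame places because $M$ is unipotent.
Choosing $\chi$ ramified at the relevant places, we see from (\ref{nr}) that every finite subset of $H^2_S(M)$ lies in some $Z(\chi)$.
This proves the surjectivity.

The rule $e\cup\chi\mapsto e\ot\chi$ is a well-defined linear map $s_\chi\colon Z(\chi)\to Q$.
It suffices to show that
\begin{equation}
\label{glue}
s_\chi(\eta)=s_{\chi'}(\eta)\quad\text{for }\eta\in Z(\chi)\cap Z(\chi').
\end{equation}
For then the $s_\chi$ glue to a linear map $H^2_S(M)\to Q$, which is a left inverse of the cup product.

The map $H^2(G_w,M)\to H^0(M^\vee)^*$ is onto.
So by (D3), for each $v\neq w$ in the support of $\eta$ there is a global class supported in $\{v,w\}$ which agrees with $\eta$ at $v$.
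It lies in $Z(\chi)\cap Z(\chi')$, by (\ref{Z}).
The difference between $\eta$ and the sum of these classes is supported in $\{w\}$.
We may thus assume that $\eta$ is supported in $\{v,w\}$ for some tame $v\notin S\cup\{w\}$.

Take $\tau$ in the inertia group at $v$ on which the ramified characters are nonzero.
Scaling $\chi$ does not change $s_\chi$, so we may assume that $\chi(\tau),\chi'(\tau)\in\{0,1\}$.
The plane $H^1(G_w,\dbF_p)$ has at least three lines.
So we can choose $\psi\in X$ with $\psi(\tau)=1$ and with $\psi_w$ proportional neither to $\chi_w$ nor to $\chi'_w$.
The pair $(\chi,\psi)$ satisfies (G1).
We claim that the system
\[
y\cup\chi=y\cup\psi=\eta
\]
is solvable everywhere locally.
Outside $\{v,w\}$ take $y=0$, and at $w$ use the non-degeneracy of the cup product.
At $v$ there are two cases.
If $\chi(\tau)=1$, then (\ref{nr}) gives an unramified $y$ with $y\cup\psi_v=\eta_v$, and this $y$ works because $\chi_v-\psi_v$ is unramified.
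If $\chi(\tau)=0$, take any $y$ with $y\cup\chi_v=\eta_v$.
Adding an unramified class to $y$ preserves this equation, and by (\ref{nr}) it can be used to achieve $y\cup\psi_v=\eta_v$.

Proposition \ref{prescribed} now gives a global solution $y$.
As $y\ot(\chi-\psi)$ is null, $s_\chi(\eta)=s_\psi(\eta)$.
Likewise $s_{\chi'}(\eta)=s_\psi(\eta)$, which proves (\ref{glue}).

\medskip

(b) For $v\in S\setminus T$ write $t|_v$ as a sum of tensors $e\ot c$ with $e_v\cup c=0$, and lift each $c$ to some $b\in H^1_{S\setminus\{v\}}(k)$.
Then, modulo $H^1(M)\ot H^1_S(k)$, the tensor $t$ is a sum of tensors $e\ot b$ with $b\in H^1_T(k)$ and $e\cup b\in H^2_S(M)$.
In view of (a), it suffices to show that such an $e\ot b$ is congruent, modulo the same subspace, to a sum of null tensors of the required kind.

Choose distinct places $u_\beta,u'_\beta\notin S$, for $\beta\in k$, which split completely in $L$ and at which $e$ vanishes.
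After changing $b$ by an element of $H^1_S(k)$, we may assume that $b(G_{u_\beta})=\dbF_p+\dbF_p\beta$ and $b(G_{u'_\beta})=0$ for all $\beta$.
The support of $\eta=e\cup b$ avoids $S$ and all these places.
Choose $b'\in H^1_S(k)$ which agrees with $b$ on this support, and such that $b'(G_{u_\beta})=0$ and $b'(G_{u'_\beta})=\dbF_p+\dbF_p\beta$.
Then $(b,b')$ satisfies (G2).
The system $y\cup b=y\cup b'=\eta$ is solved locally by $e$ on the support of $\eta$, and by $0$ elsewhere.
Proposition \ref{prescribed} gives a global solution $y$, and
\[
e\ot b=(e-y)\ot b+y\ot(b-b')+y\ot b'
\]
is the desired decomposition.
\end{proof}

\section{Representations with prescribed local behavior}
\begin{lem}
\label{perturb}
Let $V'\to V$ be an epimorphism of finite modules and let $e\in H^1(V)$.
Given $S$, there is $z'\in H^1_S(V')$, with image $z\in H^1_S(V)$, such that both $E_z$ and $E_{e+z}$ have approximation at $S$.
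\end{lem}
\begin{proof}
Take $L$ which splits $V'$ and kills $e$, and a basis $(\epsilon_i)$ of $V$.
Choose distinct tame places $u_{i,\beta}\notin S$ which split completely in $L$.
Lemma \ref{WA}(a) gives $z'\in H^1_S(V')$ with $z(G_{u_{i,\beta}})=\dbF_p\epsilon_i+\dbF_p\beta\epsilon_i$ for all $i$ and all $\beta\in k$.
Then $z$ and $e+z$ satisfy (G2), and Corollary \ref{generic WA} applies.
\end{proof}

\begin{lem}
\label{Grunwald}
Let $\rho\colon G\to\U_m(k)$ be such that $M_\rho$ has approximation at $S$; for instance, let $m=1$.
For $v\in S$ let $\pi_v\colon G_v\to\U_n(k)$ have upper left corner $\rho|_{G_v}$.
Then there is $\hat\rho\colon G\to\U_n(k)$ with upper left corner $\rho$ such that $\hat\rho|_{G_v}$ and $\pi_v$ have the same superdiagonal for all $v\in S$.
\end{lem}
\begin{proof}
We use induction on $n-m$.
Let $n>m$, and let $\rho[e_v]$ be the corner of $\pi_v$ of size $m+1$.
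Choose $e\in Z^1(G,M_\rho)$ which is cohomologous to $e_v$ on $G_v$ for all $v\in S$.
By Lemma \ref{perturb} we may assume that $M_{\rho[e]}$ has approximation at $S$.
Conjugating $\pi_v$ in $\U_n(k)$ does not change its superdiagonal, and can make its corner equal to $\rho[e]|_{G_v}$.
Now replace $\rho$ by $\rho[e]$.
\end{proof}

For $n\geq1$ let $C_n^T$ be the span of the symbols of all $\rho\colon G\to\U_{n+1}(k)$ with $\rho_{n,n+1}\in H^1_T(k)$.
Put $C_0^T=k$.

\begin{prop}
\label{tails}
Let $v\in S$, $m\geq0$ and $j\geq1$.
Every element of $C_m^{\{v\}}\ot C_j(G_v)$ is obtained from an element of $C_{m+j}^{S\setminus\{v\}}$ by restricting the last $j$ factors to $G_v$.
\end{prop}
\begin{proof}
Write $\rho^{(i)}$ for the upper left corner of $\rho$ of size $i$.
We first show that $C_m^{\{v\}}$ is spanned by the symbols of those $\rho\colon G\to\U_{m+1}(k)$ for which
\begin{equation}
\label{good}
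\rho|_{G_v}=\rho^{(m)}|_{G_v}\oplus1,\quad\text{and $M_\rho$ has approximation at $S$.}
\end{equation}
This is clear for $m=0$.
So let $m\geq1$, and let $\rho_{m,m+1}$ vanish at $v$.

We may assume that $M'=M_{\rho^{(m-1)}}$ has approximation at $S$.
For $m\leq2$ this is automatic.
For $m\geq3$ write
$\rho=\left(\begin{smallmatrix}\alpha&\gamma\\0&\delta\end{smallmatrix}\right)$,
with $\delta$ of size $3$.
For fixed $\alpha,\delta$, the possible blocks $\gamma$ correspond linearly to the cocycles $\gamma\delta^{-1}$ with values in $\Hom_k(M_\delta,M_\alpha)$, and $\sym\rho$ is linear in $\gamma$.
Taking the first column is an epimorphism $\Hom_k(M_\delta,M_\alpha)\to M_\alpha$, which sends $\gamma\delta^{-1}$ to the cocycle defining $M'$.
So Lemma \ref{perturb} expresses $\sym\rho$ as a difference of two symbols, with the same $\alpha,\delta$, for which $M'$ has approximation at $S$.

Now write $\rho=\rho^{(m)}[y]$.
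The cocycle $y|_{G_v}$ takes values in $M'$, so it extends to a cocycle $G\to M'$.
Subtracting this extension from $y$ does not change $\sym\rho$, and achieves $y|_{G_v}=0$.
Finally, Lemma \ref{perturb} gives a cocycle $z$ with $z|_{G_v}=0$ such that $\rho^{(m)}[y+z]$ and $\rho^{(m)}[z]$ satisfy (\ref{good}).
The difference of their symbols is $\sym\rho$.

It remains to treat $\sym\rho\ot\sym\pi$, where $\rho$ satisfies (\ref{good}) and $\pi\colon G_v\to\U_{j+1}(k)$.
Apply Lemma \ref{Grunwald} with $\pi_v=\rho^{(m)}|_{G_v}\oplus\pi$, and with $\pi_u=\rho|_{G_u}\oplus1^{\oplus j}$ for the other $u\in S$.
Then $\sym{\hat\rho}$ is as required.
\end{proof}

\section{Proof of Theorem B}
Let $A_n\subseteq H^{\ot n}$ be the space defined by the local conditions of Theorem B.
Diagonal blocks of unitriangular representations are representations, so $C_n\subseteq A_n$.
By definition $A_n\subseteq A_{n-j}\ot H^{\ot j}$.
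The conditions with $j=2$, together with $\Sha^2(k)=0$, give $A_n\subseteq R_n$.
Put
\[
A_n^T=A_n\cap\bigl(H^{\ot(n-1)}\ot H^1_T(k)\bigr),\qquad A_0^T=k.
\]
Theorem B is the case $T=\emptyset$ of the following result.

\begin{thm}
$A_n^T=C_n^T$ for all $n$ and $T$.
\end{thm}
\begin{proof}
This is clear for $n\leq1$.
Let $n\geq2$, assume the assertion in smaller degrees, and let $t\in A_n^T$.

\medskip

\textsl{Step 1: For every $S_0\supseteq T$ there is $t_1\in C_n^T$ with $t-t_1\in A_n^{S_0}$.}

Let $v\in S_0\setminus T$, and let $r_j$ denote the restriction of the last $j$ factors to $G_v$.
Suppose that $r_1(t)\neq0$, and take the largest $j\leq n$ with $r_j(t)\neq0$.
Then
\[
r_j(t)\in A_{n-j}^{\{v\}}\ot C_j(G_v)=C_{n-j}^{\{v\}}\ot C_j(G_v).
\]
By Proposition \ref{tails}, subtracting an element of $C_n^{S_0\setminus\{v\}}\subseteq C_n^T$ from $t$ makes $r_j(t)=0$.
Repeating this, we reach $r_1(t)=0$.
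The restrictions of the last factor to the other places of $S_0$ are not affected, so we may treat the places one after another.

\medskip

\textsl{Step 2: Lifting $t$ to a module.}

Let $P=\bigoplus_\rho M_\rho$, where $\rho$ runs over a finite family of homomorphisms $G\to\U_{n-1}(k)$.
Give $H^{\ot(n-2)}$ the trivial action, and define a module homomorphism $\Phi\colon P\to H^{\ot(n-2)}$ by sending $m\in M_\rho$ to $\sym\rho$ times the last coordinate of $m$.
Its kernel $N$ and image $V$ give an exact sequence of unipotent modules
\[
0\to N\xrightarrow{\ \iota\ }P\xrightarrow{\ \Phi\ }V\to0.
\]
The induced map $\Phi_*\colon H^1(P)\to V\ot H\subseteq H^{\ot(n-1)}$ sends $e\in H^1(M_\rho)$ to $\sym{\rho[e]}$.
We also write $\Phi_*$ and $\iota_*$ for their tensor products with the identity of $H$.

By induction, $t\in C_{n-1}\ot H$.
So for a suitable family we have $t=\Phi_*\tilde t$ with $\tilde t\in H^1(P)\ot H$.
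Choose $S_0\supseteq T$ outside which $\tilde t$ is split, and then $t_1$ as in Step 1.
By (\ref{lifting}), after enlarging the family we have $t_1=\Phi_*\tilde t_1$ for a sum $\tilde t_1$ of null tensors.
The tensor $\tilde t$ remains split outside $S_0$.
We now fix $P$, a field $L$ which splits it, and a set $S\supseteq S_0$ which is large for $L$.

For $v\in S_0$ we have $(\tilde t-\tilde t_1)|_v\in\Ker(\Phi_*)\ot H_v$.
Choose $r\in\Ker(\Phi_*)\ot H$ with $r|_v=(\tilde t-\tilde t_1)|_v$ for $v\in S_0$, and $r|_v=0$ for $v\in S\setminus S_0$.
Then $\tilde t_2=\tilde t-\tilde t_1-r$ satisfies
\begin{equation}
\label{t2}
\Phi_*\tilde t_2=t-t_1,\quad\tilde t_2\in H^1(P)\ot H^1_T(k),\quad\tilde t_2\text{ is split at all }v\in S.
\end{equation}

\medskip

\textsl{Step 3: Removing the cup product.}

Since $t-t_1\in R_n$, the class $\cup\tilde t_2$ maps to zero in $H^2(V)=V\ot H^2(k)$.
Hence $\cup\tilde t_2=\iota_*\eta$ with $\eta\in H^2(N)$.
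For $v\in S$ we have $\iota_*\eta_v=0$, so $\eta_v$ comes from $H^1(G_v,V)$ under the connecting map.
The trivial module $V$ has approximation at $S$.
After changing $\eta$ by the image of a class in $H^1(V)$, we may therefore assume that $\eta\in H^2_S(N)$.

Theorem \ref{relations}(a), applied to $N$, gives $r'\in H^1(N)\ot H^1_S(k)$ with $\cup r'=\eta$.
The tensor $\tilde t_2-\iota_*r'$ still satisfies (\ref{t2}), and its cup product is zero.
By Theorem \ref{relations}(b), applied to $P$, it is a sum of null tensors $e\ot b$ with $b\in H^1_T(k)$.
Each component $e_\rho\in H^1(M_\rho)$ of such an $e$ satisfies $e_\rho\cup b=0$.
So (\ref{lifting}) gives
\[
\Phi_*(e\ot b)=\sum_\rho\sym{\rho[e_\rho]}\ot b\in C_n^T.
\]
Thus $t-t_1\in C_n^T$, whence $t\in C_n^T$.
\end{proof}

Combining Theorem B with Proposition \ref{local}(b),(c) and Lemma \ref{inclusions}, we obtain:

\begin{cor}
\label{low degrees}
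One has $C_m(G)=K_m(G)=R_m(G)$ for $m\leq q$.
A tensor $t\in R_{q+1}(G)$ lies in $C_{q+1}(G)$ if and only if its restriction $t_v\in H_v^{\ot(q+1)}$ lies in $C_{q+1}(G_v)$ for every tame place $v$.
\end{cor}

\section{Proof of Theorems A and A'}
The local obstructions in degree $q+1$ can be removed one at a time by tensors which vanish on group elements.

\begin{lem}
\label{one place}
For every tame place $v$ there is $s\in H*C_q(G)$ such that $s_v$ spans $R_{q+1}(G_v)/C_{q+1}(G_v)$, and $s_u\in C_{q+1}(G_u)$ for all tame $u\neq v$.
\end{lem}
\begin{proof}
Let $a\neq0$ be an unramified class in $H^1(G_v,\dbF_p)$.
Choose $b\in H$ which is ramified at $v$.
Choose $\chi_1\in H^1(G,\dbF_p)$ which equals $a$ at $v$ and vanishes at the other places where $b$ ramifies.
Let $S$ be the set of places where $b$ or $\chi_1$ ramifies.
As $\chi_1$ satisfies (G1) for $L=F(\mu_p)$, the module $E_{\chi_1}$ has approximation at $S$.
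Lemma \ref{Grunwald} and Proposition \ref{local}(a) give $\rho\colon G\to\U_{q+1}(k)$, with superdiagonal $\chi_1,\ldots,\chi_q$, such that all $\chi_i$ equal $a$ at $v$, and $\chi_2$ vanishes on $S\setminus\{v\}$.

Put $s=b*\sym\rho$.
The assertion at $v$ is Proposition \ref{local}(d).
For $u\in S\setminus\{v\}$ we have $s_u=0$.
Let $u\notin S$ be tame, with $s_u\neq0$.
Then $\sym\rho_u$ is a chain whose first entry is unramified, so all its entries are unramified.
So is $b_u$.
Hence $s_u$ is a multiple of the unramified chain.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $t\in K_{q+1}(G)$.
At almost all tame places $t_v$ is a multiple of the unramified chain, so it lies in $C_{q+1}(G_v)$.
By Lemma \ref{one place}, after subtracting from $t$ a linear combination of elements of $H*C_q(G)$, we have $t_v\in C_{q+1}(G_v)$ at all tame places.
Then $t\in C_{q+1}(G)$, by Corollary \ref{low degrees}.
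The same corollary gives $K_m(G)=C_m(G)$ for $m\leq q$.
Now apply Lemma \ref{criterion}(b).
\end{proof}

\begin{proof}[Proof of Theorem A']
The image of a continuous representation $\bar G\to\GL_n(\bar\dbF_p)$ is a finite $p$-group.
So it is conjugate into $\U_n(k)$ for some finite $k$, and the representation kills $\bar G_{(n)}$.
For the converse, note that $G/G_{(n)}=\bar G/\bar G_{(n)}$, and apply Theorem A with $q\geq n-2$.
If the global field has characteristic $p$, then $\bar G$ is a free pro-$p$ group \cite[\S6.1]{NSW}, and we use \cite[Th.~A]{Efrat14} instead.
\end{proof}

\section{Examples}
We finish by showing that the obstructions at the tame places do occur, first in the group algebra and then in the group.

\begin{proof}[Proof of Theorem C(a)]
For $n\leq q+1$ use Corollary \ref{low degrees} and Lemma \ref{criterion}(a).
Let $m=n-1>q$, and let $v$ be tame.
The restriction map $K_m(G)\to R_m(G_v)$ is surjective.
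Indeed, this may be checked over an extension of $k$ with at least $m$ elements, where it follows from Proposition \ref{local}(c) and Lemma \ref{Grunwald}.
Over $k$ itself, $C_m(G)$ maps into $C_m(G_v)\neq R_m(G_v)$.
So $C_m(G)\neq K_m(G)$, and Lemma \ref{criterion}(a) applies again.
\end{proof}

For part (b) we need some polynomials over $\dbF_p$.
Put $\omega(x,y)=x^qy-xy^q$.
Let $P_0,\ldots,P_5$ and $u_1,\ldots,u_5$ be pairs of variables, with $u_i=(x_i,y_i)$.
In an associative algebra,
\[
[Z_1,[Z_2,[Z_3,[Z_4,Z_5]]]]=\sum_{\pi\in\Pi}\pm Z_{\pi(1)}\cdots Z_{\pi(5)},
\]
where $\Pi$ is a set of $16$ permutations which contains the identity and is closed under reversal of words.
For $f\in\dbF_p[u_1,\ldots,u_5]$ and $\pi\in\Pi$, let $f^\pi(P_0,\ldots,P_5)$ be obtained by the substitution $u_{\pi(j)}=P_{j-1}-P_j$.
The map $f\mapsto f^\pi$ is an isomorphism onto the ring of polynomials which are invariant under simultaneous translation of the $P_j$.

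\begin{lem}
\label{polynomial}
For every $d\geq24q+24$ there is a homogeneous $f\neq0$ of degree $d$ such that $f^\pi$ lies in the ideal $(\omega(P_0),\ldots,\omega(P_5))$ for all $\pi\in\Pi$.
\end{lem}
\begin{proof}
Let $D$ be the $6\times6$ determinant whose rows are the values of
\[
(1,\ x,\ y,\ x^q,\ y^q,\ \omega)
\]
at $P_0,\ldots,P_5$.
It lies in the ideal and is homogeneous of degree $3q+3$.
It is nonzero, since the six polynomials are linearly independent.
Translations act on their span by unitriangular matrices, so $D$ is translation invariant.
Thus for each $\pi$ there is a unique $D_\pi$ with $(D_\pi)^\pi=D$.
Reversing $\pi$ amounts to the substitution $P_j\mapsto-P_{5-j}$, so it changes $D_\pi$ at most by a sign.
Let $f$ be the product of $x_1^{d-24q-24}$ and eight polynomials $D_\pi$, one for each pair of mutually reverse elements of $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem C(b)]
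Take $f$ as in Lemma \ref{polynomial}, with $d=n-6$.
Choose a tame place $v$ with $\mu_{p^2}\subset F_v$.
The cup product on $H_v$ is then alternating, so orthogonal classes are linearly dependent.
Choose $\tau,\varphi\in G_v$ which form a basis of $G_v/G_v^p[G_v,G_v]$.
Choose five further tame places $v_i$, elements $\zeta_i\in G_{v_i}$, and $\psi_i\in H^1(G_{v_i},\dbF_p)$ with $\psi_i(\zeta_i)=1$.

To a monomial $\prod_ix_i^{a_i}y_i^{b_i}$ of degree $d$ we attach the commutator
\[
[\zeta'_1,[\zeta'_2,[\zeta'_3,[\zeta'_4,\zeta'_5]]]]\in G_{(n-1)},
\]
where $\zeta'_i$ arises from $\zeta_i$ by applying $[\varphi,\cdot\,]$ $b_i$ times and then $[\tau,\cdot\,]$ $a_i$ times.
Let $\sigma$ be the product of these commutators, in some order, with exponents lifting the coefficients of $f$.

Let $k'/k$ be a finite extension and $\rho\colon G\to\U_n(k')$.
Let $X,Y,Z_i$ be the superdiagonal parts of $\rho(\tau),\rho(\varphi),\rho(\zeta_i)$.
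Adjacent superdiagonal entries of $\rho$ are linearly dependent on $G_v$, so $XY=YX$.
As our commutators have weight $n-1$, the matrix $\rho(\sigma)-1$ is the corresponding linear combination of Lie brackets of the matrices $(\ad X)^{a_i}(\ad Y)^{b_i}Z_i$.
Writing $\ad$ as left minus right multiplication, we get
\begin{equation}
\label{expansion}
\rho(\sigma)-1=\sum_{\pi\in\Pi}\pm\,\mathrm{ev}_\pi(f^\pi),
\end{equation}
where $\mathrm{ev}_\pi$ is the linear map given by
\[
g_0(P_0)\cdots g_5(P_5)\mapsto g_0(X,Y)Z_{\pi(1)}g_1(X,Y)\cdots Z_{\pi(5)}g_5(X,Y).
\]

First let $k'=k$.
An entry of $\omega(X,Y)$ involves $q+1$ consecutive superdiagonal entries of $\rho|_{G_v}$.
It is zero if one of them is zero.
Otherwise they are all multiples of one $\chi\in H_v$, and the entry is a multiple of $\omega(\chi(\tau),\chi(\varphi))=0$.
Thus $\omega(X,Y)=0$.
By (\ref{expansion}) and the choice of $f$, we have $\rho(\sigma)=1$ for every $\rho\colon G\to\U_n(k)$.

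It remains to show that $\sigma\notin G_{(n)}$.
Let $g$ be a nonzero component of $f^{\rm id}$ which is homogeneous in each $P_j$, say of degree $d_j$.
Choose $k'$ and $Q_0,\ldots,Q_5\in(k')^2$ with $g(Q_0,\ldots,Q_5)\neq0$.
Define $\chi_j\in H^1(G_v,k')$ by $(\chi_j(\tau),\chi_j(\varphi))=Q_j$.
By Proposition \ref{local}(a), there is a representation of $G_v$ of dimension $d_j+1$ with all superdiagonal entries equal to $\chi_j$ (take the trivial one if $\chi_j=0$).
The direct sum of these six representations has dimension $n$.
At $v_i$ take the $n$-dimensional unitriangular representation whose only nonzero entry off the diagonal is $\psi_i$, in position $(s_i,s_i+1)$, where $s_i=\sum_{j<i}(d_j+1)$.
Lemma \ref{Grunwald} over $k'$ gives $\rho\colon G\to\U_n(k')$ with these superdiagonals at $v,v_1,\ldots,v_5$.

For this $\rho$, a product of $n-1$ matrices occurring in (\ref{expansion}) vanishes unless $Z_i$ is its $s_i$th factor for every $i$.
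So only the identity permutation and the component $g$ contribute, and
\[
\rho(\sigma)_{1n}=\pm g(Q_0,\ldots,Q_5)\neq0.
\]
Since $\rho$ is trivial on $G_{(n)}$, we conclude that $\sigma\notin G_{(n)}$.
\end{proof}

\end{document}
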